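\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\sH}{\mathsf H}
\newcommand{\Mbar}{\overline M}
\newcommand{\tp}{\widetilde\psi}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}
\title[GW invariants and genus one fibrations]{Gromov--Witten invariants and genus one fibrations of degree at most five}
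\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N35, 14J32, 11F11}
\keywords{Gromov--Witten invariants, genus one fibration, multisection, quasimodular form, holomorphic anomaly equation}

\begin{document}
\begin{abstract}
Let $X\to B$ be a flat genus one fibration of smooth projective varieties whose relative canonical bundle comes from $B$. Suppose that it has a relatively ample divisor of fiber degree $N\leq5$. We prove that its Gromov--Witten series, in every genus and base class, are quasimodular for $\Gamma_1(N)$ and satisfy the holomorphic anomaly equation. No section is needed, and fibers may be reducible or nonreduced. For Calabi--Yau threefolds we obtain, to all orders in the string coupling, the modular transformation law predicted for fibrations with multisections.
\end{abstract}
\maketitle

\section{Introduction}

Huang, Katz, and Klemm predicted that the partition function of an elliptic Calabi--Yau threefold in a fixed base class transforms as a Jacobi form \cite{HKK}. Many fibered threefolds have no section. Fierro Cota, Klemm, and Schimannek extended the prediction to these, and to reducible fibers, with $\Gamma_1(N)$ in place of $\mathrm{SL}_2(\Z)$ for a multisection of degree $N$ \cite{FCKS}. Knapp, Scheidegger, and Schimannek added the case $N=5$ \cite{KSS}. Why should the sum over all curves above a base class be modular? Theorem~\ref{thm:main} proves that it is, in every genus, for polarizations of degree at most five. Corollary~\ref{cor:CY} gives the resulting law for the partition function.

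For a Weierstrass threefold, Zhao analyzes the part of this sum lying over one smooth base curve \cite{Zhao}. The sections over the curve are graded by their Mordell--Weil height, and each rigid section contributes an infinite product. Over a $(-1)$-curve, modularity then comes from the theta series of $E_8$. When the base curve moves, however, its Mordell--Weil lattice jumps, and without a section there is no distinguished origin for the heights. Our argument does not enumerate the curves.

In Gromov--Witten (GW) theory, Okounkov and Pandharipande proved quasimodularity for an elliptic curve \cite{OkP}. Oberdieck and Pixton proved its anomaly equation and conjectured both properties for elliptic fibrations \cite{OP1,OP2}. They established the conjectures numerically for the rational elliptic surface and deduced modularity for the Schoen threefold. Lho and Wang obtained related results for quasimap and twisted theories \cite{Lho,Wang}. Pioline and Schimannek derive the $\Gamma_1(N)$ law from a conjectural wave function property, and they construct many examples with $N\leq5$ \cite{PS}.

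All varieties are complex. Cohomology has complex coefficients, the degree of a class is half its real degree, and Koszul signs are suppressed. Let $\pi:X\to B$ be a flat morphism of smooth connected projective varieties with connected one-dimensional fibers. Assume that $\omega_{X/B}=\pi^*L$ for a line bundle $L$, as is automatic when $K_X$ is trivial. Let $H$ be a $\pi$-ample divisor of degree $N$ on the fibers, and put
\[ h:=\tfrac1{2N}\pi_*(H^2),\qquad W:=H-\pi^*h. \]
Then $\pi_*W=N$ and $\pi_*W^2=0$. Hence $H^*(X)=V_0\oplus V_1\oplus V_2$, where
\[ V_0:=\pi^*H^*(B),\qquad V_1:=\{\gamma\mid\pi_*\gamma=\pi_*(W\gamma)=0\},\qquad V_2:=W\cdot V_0. \]

For a curve class $\beta$ on $B$, call $(g,n,\beta)$ stable if $\beta\ne0$ or $2g-2+n>0$. Following \cite{OP1}, we use the cotangent classes $\psi_i$ pulled back from $\Mbar_{g,n}(B,\beta)$. With $q=e^{2\pi i\tau}$, define
\begin{equation}\label{eq:series}
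\langle\gamma_1\psi^{a_1},\dots,\gamma_n\psi^{a_n}\rangle_{g,\beta}:=\sum_{\pi_*b=\beta}q^{W\cdot b}\int_{[\Mbar_{g,n}(X,b)]^{\mathrm{vir}}}\prod_i\ev_i^*(\gamma_i)\,\psi_i^{a_i}.
\end{equation}

Our modular forms are holomorphic on the upper half-plane $\mathbb H$ and meromorphic at the cusps. A quasimodular form for $\Gamma_1(N)$ is a polynomial, with modular coefficients, in the weight two series
\[ C:=-\frac1{24}+\sum_{k\geq1}\Bigl(\sum_{l\mid k}l\Bigr)q^{Nk}. \]
This polynomial is unique, so $\partial/\partial C$ is defined. Let $\sum_ke_k\otimes e^k$ be the class of the diagonal of $B$.

\begin{theorem}\label{thm:main}
Suppose that $N\leq5$. For $\gamma_i\in V_{w_i}$, the series \eqref{eq:series} is a quasimodular form for $\Gamma_1(N)$ of weight $2g-2+\sum_iw_i$. Its character $\chi_\beta$ has finite order, depends only on $h\cdot\beta$ and $L\cdot\beta$, and satisfies
\begin{equation}\label{eq:character}
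\chi_\beta\begin{pmatrix}1&1\\0&1\end{pmatrix}=e^{-2\pi i\,h\cdot\beta},\qquad\chi_\beta\begin{pmatrix}1&0\\N&1\end{pmatrix}=(-1)^{L\cdot\beta}.
\end{equation}
Moreover, writing $\Gamma$ for the list of insertions, we have
\begin{equation}\label{eq:HAE}
\begin{aligned}
\frac{\partial}{\partial C}\langle\Gamma\rangle_{g,\beta}={}&\sum_k\langle\Gamma,\pi^*e_k,\pi^*e^k\rangle_{g-1,\beta}+\sum_k\sum\langle\Gamma_1,\pi^*e_k\rangle_{g_1,\beta_1}\langle\Gamma_2,\pi^*e^k\rangle_{g_2,\beta_2}\\
&-2\sum_i\langle\dots,(\pi^*\pi_*\gamma_i)\psi^{a_i+1},\dots\rangle_{g,\beta}.
\end{aligned}
\end{equation}
The unlabeled sum runs over ordered splittings of $\Gamma$, $g$, and $\beta$ for which both factors are stable.
\end{theorem}

Now let $X$ be a threefold with trivial canonical bundle and $H^1(X,\OO_X)=0$. Write $N_{g,b}$ for its GW invariants. For $m\in V_1\cap H^2(X)$, define $Z_\beta$ by
\[ F_{g,\beta}:=\sum_{\pi_*b=\beta}N_{g,b}\,q^{W\cdot b}e^{2\pi i\,m\cdot b},\qquad\sum_\beta Z_\beta(\tau,u,m)v^\beta:=\exp\sum_{g\geq0,\ \beta\ne0}(2\pi u)^{2g-2}F_{g,\beta}v^\beta. \]
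We expand $Z_\beta$ as a Laurent series in $u$ and a power series in $m$.

\begin{corollary}\label{cor:CY}
Suppose that $N\leq5$, and put $\iota_\beta:=\beta\cdot(\beta+K_B)u^2-\beta\cdot\pi_*(m^2)$. The coefficients of $Z_\beta$ are holomorphic on $\mathbb H$. For $\sigma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\Gamma_1(N)$,
\[ Z_\beta\Bigl(\sigma\tau,\frac u{c\tau+d},\frac m{c\tau+d}\Bigr)=\chi_\beta(\sigma)\exp\Bigl(\frac{\pi i\,c\,\iota_\beta}{N(c\tau+d)}\Bigr)Z_\beta(\tau,u,m). \]
\end{corollary}

If $m$ is the Shioda class of a section, then $-\pi_*(m^2)$ is its height divisor, so the index in $m$ is the one discussed in \cite[\S2]{Zhao}. If $h^{1,1}(X)=h^{1,1}(B)+1$, every multisection is $\pi$-ample. The corollary therefore gives the transformation law of \cite{FCKS,KSS,PS} for all such flat fibrations with a multisection of degree at most five. For $N=1$ it is the law of \cite{HKK}.

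The conjectures contain two further assertions that we do not prove. One is the elliptic transformation law in $u$, which Oberdieck and Shen establish for Weierstrass models and reduced base classes \cite{OS}. The other is the precise order of the poles at the cusps. Our method also stops at $N=5$, where the classical models of genus one curves end.

The proof realizes $X$ as a component of the fixed locus of a $\C^*$-action on a space $Y$ that is Fano over $B$. In each base class, the invariants of $Y$ are Laurent polynomials. We recover those of $X$ from them by a graph sum whose coefficients are rational functions on the modular curve. This strategy is modeled on the work of Chang, Guo, and Li on the quintic \cite{CGL}. Related constructions appear in \cite{FL,GJR}. The localization argument follows Givental \cite{Giv} and Coates, Givental, and Tseng \cite{CGT}, and graph sums over a base were introduced in \cite[Appendix~A]{OP2}. Three points are particular to our setting: the choice of $Y$, the control of $V_1$ without information about the singular fibers, and the regularity at the elliptic point of $\Gamma_1(3)$.

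Section~\ref{sec:models} describes the models and their periods. Sections~\ref{sec:localization} and~\ref{sec:summand} construct $Y$ and separate the contribution of $X$. Section~\ref{sec:leading} computes this contribution, Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:CY} treats threefolds.

\section{Genus one models and their periods}\label{sec:models}

The cases $N=1,2$ will follow from $N=4$. Until then we take $N=3,4,5$ and put $(r,d)=(1,3)$, $(1,2)$, $(2,1)$, respectively. Projective and Grassmann bundles parametrize subspaces. We write $\mathcal S$ for the tautological subbundle and $\OO(1):=\det\mathcal S^\vee$.

\begin{lemma}\label{lem:model}
There are vector bundles $E$ and $M$ on $B$, of ranks $N$ and $N/d$, such that $X$ is the zero scheme of a transverse section $s$ of $\OO(d)\otimes M$ on $G:=\Gr(r,E)$. On $X$, the bundle $\OO(1)$ agrees with $H$ up to a pullback from $B$.
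\end{lemma}
\begin{proof}
By \cite[Proposition~7.6]{Kollar}, $R^1\pi_*\omega_X=\omega_B$, so $R^1\pi_*\OO_X$ is a line bundle. Every fiber $D$ is therefore a Gorenstein curve with $\omega_D\cong\OO_D$ and $h^0(\OO_D)=1$. For a proper subcurve $D'$, the space $H^1(\OO_{D'})$ is dual to $\Hom(\OO_{D'},\OO_D)=0$, so $p_a(D')\leq0$. Thus $H\cdot D'\geq2p_a(D')+1$ for all subcurves, including $D$. By \cite[Theorem~1.1]{CFHR}, $H|_D$ is very ample. Its negative powers have no sections, and $h^0(H|_D)=N$.

Let $Z$ be a general hyperplane section of $D$, and trivialize $H|_Z$ by a second general linear form. The image $J$ of $H^0(H|_D)$ in $\OO_Z$ contains $1$ and is the kernel of the residue map. For the perfect residue pairing, $J^\perp=\C\cdot1$. If $a\perp J^2$, then $aJ\subset\C\cdot1$, which forces $a=0$ because $\dim J\geq2$. Hence $J^2=\OO_Z$. It follows that the section ring of $H|_D$ is generated in degree one and is Gorenstein with $h$-vector $(1,N-2,1)$. So $D$ is a cubic, an intersection of two quadrics, or the Pfaffian locus of an alternating $5\times5$ matrix of linear forms \cite{BE}. For $N=3,4$, take $E=(\pi_*H)^\vee$ and let $M^\vee$ be the bundle of equations.

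For $N=5$, put $V=(\pi_*H)^\vee$. The Betti numbers of the fibers are constant, so their minimal resolutions form a resolution of $X\subset\PP(V)$ by twists of bundles on $B$. As in \cite{BE}, the product on $\mathrm{Tor}$ makes the middle differential alternating. It is thus a map $V\otimes L'\to\Lambda^2E$, with $E$ of rank five and $L'$ a line bundle. This map is injective on every fiber. Otherwise all five Pfaffians would vanish to second order at some point of $\PP(V)$, and $X$ would be singular there. Hence $X=\PP(V)\cap\Gr(2,E)$ in $\PP(\Lambda^2E)$, and we let $M$ be the cokernel.
\end{proof}

Since a pullback does not change $W$, we may take $H=c_1(\OO(1))$. We often omit pullbacks from the notation. Let $H_i$, $\varepsilon_j$, and $\mu_j$ be the Chern roots of $\mathcal S^\vee$, $E$, and $M$. With $k=\sum_ik_i$, set
\begin{equation}\label{eq:IX}
I_X:=\sum_{k_1,\dots,k_r\geq0}(-1)^{(r-1)k}x^k\prod_{i<i'}\frac{H_i-H_{i'}-(k_i-k_{i'})z}{H_i-H_{i'}}\cdot\frac{\prod_j\prod_{l=1}^{dk}(dH+\mu_j-lz)}{\prod_{i,j}\prod_{l=1}^{k_i}(H_i+\varepsilon_j-lz)}.
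\end{equation}
Write $I_X=I_0(x)\bigl(1-\xi_0/z+O(z^{-2})\bigr)$ and $I_0=\sum_ka_kx^k$. Let $\theta:=x\,d/dx$ and
\[ \delta:=1-Ax-cx^2,\qquad\mathcal D:=\theta\delta\theta-a_1x-cx^2,\qquad(A,c,a_1)=(27,0,6),\ (16,0,4),\ (11,1,3). \]

We use the following classical facts, for which see \cite{BCKS,Beukers,Zagier}. If the $\varepsilon_j$ and $\mu_j$ vanish, then $\xi_0=H\log(q/x)$, where $I_0$ and $I_0\log q$ solve $\mathcal D$. They satisfy $\theta\log q=1/(\delta I_0^2)$. The inverse series $x=q+O(q^2)$ is a Hauptmodul for $\Gamma_1(N)$, and $I_0$ is a modular form of weight one. The zeros of $x\delta$ are cusps, and $\delta$ vanishes at the cusp $0$. For $N=4,5$, the remaining cusp is $x=\infty$, and $I_0$ has no zero on $\mathbb H$. For $N=3$, the point $x=\infty$ is elliptic. Over it, $x$ has triple poles and $I_0$ has simple zeros, and $I_0$ has no other zero.

\begin{lemma}\label{lem:mirror}
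One has $h=\frac1{2d}L-\frac rNc_1(E)$ and $\xi_0=W\log(q/x)-\frac12L\log\delta$.
\end{lemma}
\begin{proof}
Both $W$ and $\xi_0$ are universal combinations of $H$, $c_1(E)$, and $c_1(M)$. They are unchanged when we twist $E$ by a line bundle and adjust $H$ and $M$ accordingly. So they are combinations of $H+\frac rNc_1(E)$ and $L=c_1(M)-rc_1(E)$, and we may set $c_1(E)=0$. Pushing forward $H^2\prod_j(dH+\mu_j)$ then gives $h=L/(2d)$.

Put $\eta_k:=\sum_{l=1}^{dk}1/l$. By \eqref{eq:IX}, we have $I_0\xi_0=HI_0\log(q/x)+L\sum_ka_k\eta_kx^k$. It remains to prove
\[ \sum_ka_k\eta_kx^k=-\tfrac1{2d}I_0\log(q/x)-\tfrac12I_0\log\delta. \]
Both sides vanish at $x=0$. Apply $\mathcal D$, using $\mathcal D(I_0f)=I_0^{-1}\theta(\delta I_0^2\theta f)$. The coefficients of $x^{k+1}$ on the two sides become
\begin{gather*}
(k+1)^2a_{k+1}(\eta_{k+1}-\eta_k)+ck^2a_{k-1}(\eta_k-\eta_{k-1}),\\
\tfrac1d(k+1)a_{k+1}+(1-\tfrac1d)A(k+\tfrac12)a_k+(2-\tfrac1d)cka_{k-1}.
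\end{gather*}
These agree for $d=1$. For $d=2,3$ they agree because $c=0$ and $(k+1)^2a_{k+1}=A(k+\frac1d)(k+1-\frac1d)a_k$.
\end{proof}

Define
\begin{equation}\label{eq:unit}
\varpi_\beta:=x^{-h\cdot\beta}\delta^{L\cdot\beta/2}.
\end{equation}
For $N=4,5$ this is holomorphic and nowhere zero on $\mathbb H$. For $N=3$ it is meromorphic, since $L/2-h=c_1(M)/3$ and $x$ has triple poles. A power of $\varpi_\beta$ is $\Gamma_1(N)$-invariant, so $\varpi_\beta$ transforms by a character $\chi_\beta$ of finite order. Its expansions at the cusps $\infty$ and $0$ give \eqref{eq:character}.

\section{Localization over the base}\label{sec:localization}

We first enlarge $G$ by one coordinate. For $r=1$, put $E_1:=\det M$. Let $G'$ be the weighted projective bundle of $E\oplus E_1$, with weights $1$ and $d$, regarded as a smooth stack. For $r=2$, put $E_1:=E$ and $G':=\Gr(2,E\oplus\OO_B)$. In both cases $G\subset G'$ is the zero locus of a section $v$ of $\OO(d)\otimes E_1$. It is the new coordinate when $r=1$, and it consists of the new Pl\"ucker coordinates when $r=2$. The section $s$ extends to $G'$ by the same formula. Let $B'$ be the total space of $U:=\Hom(E_1,M)$, with tautological section $t$, and define
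\[ Y:=\{s=tv\}\subset G'\times_BB'. \]
Let $\C^*$ act on the new summand so that $v$ has weight $\lambda$, and give $t$ weight $-\lambda$.

Over $v\ne0$, the space $Y$ is an affine bundle. Along $v=0$ it is smooth because $s$ is transverse on $G$. Thus $Y$ is smooth, and it is proper over $B'$. Its fixed locus is $F=X\sqcup G''$, where $G''$ is a $\boldsymbol\mu_d$-gerbe over $B$ for $r=1$ and is $\PP(E)$ for $r=2$. The normal bundle of $X$ is $N_{G/G'}\oplus U$. Its first summand has rank $r$, weight $\lambda$, and first Chern class $dH$ modulo classes from $B$. By adjunction, $c_1(Y)$ is also $dH$ modulo classes from $B$.

We use Chen--Ruan cohomology and coarse cotangent classes, as in \cite{Tseng}. Let $\HH$ be the equivariant cohomology of $Y$. After inverting $\lambda$, we identify it with $H^*(F)[\lambda^{\pm1}]$. Let $\Omega^Y$ denote the equivariant correlators of $Y$ defined as in \eqref{eq:series}, with $Q^{H\cdot b}$ in place of $q^{W\cdot b}$. Put
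\[ y:=Q^{1/d},\qquad x:=Q/\lambda^d,\qquad\RR:=\C[y^{\pm1},\lambda^{\pm1},\delta^{-1}]. \]
We give $y$, $\lambda$, and $z$ degree one. Note that $\theta=Q\,\partial/\partial Q$.

\begin{lemma}\label{lem:finite}
Each correlator of $\Omega^Y$ is a homogeneous Laurent polynomial in $y$ and $\lambda$.
\end{lemma}
\begin{proof}
On effective classes $b$ over $\beta$, the degree $H\cdot b$ is bounded below. Push the integrand forward along the proper map $\Mbar_{g,n}(Y,b)\to\Mbar_{g,n}(B',\beta)$. The resulting equivariant homology class has dimension $dH\cdot b$ plus a constant, so it vanishes for large $H\cdot b$.
\end{proof}

We next recall Givental's graph sums \cite{Giv}, \cite[\S2]{PPZ}, with base classes as additional labels. Let $\Omega$ be a family of correlators on a space with unit $1$ and inverse pairing $\Delta$. Let $P(z)$ be a power series of invertible operators with $P(-z)^\dagger P(z)=1$. Define $P^*\Omega$ as a sum over connected graphs whose vertices carry stable triples $(g_v,n_v,\beta_v)$. Each graph is divided by the order of its automorphism group. At the vertices we evaluate $\Omega$ with the insertions
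\begin{equation}\label{eq:graph}
P(\psi)\gamma\,\psi^a,\qquad\frac{\Delta-(P(\psi)\otimes P(\psi'))\Delta}{\psi+\psi'},\qquad\psi\bigl(1-P(\psi)1\bigr).
\end{equation}
The first goes on a leg and the second on an edge. The third goes on any number $k$ of extra markings, with a factor $1/k!$.

In a nonzero geometric correlator, the total power of $\psi$ is at most $n$ plus a constant depending on $(g,\beta)$. Hence the sum is finite if $P(0)=1$, and it converges $y$-adically if $P(0)=1+O(y)$. On generating functions, $P^*$ is a Gaussian operator followed by a linear substitution in the dilaton-shifted variables. The labels $\beta_v$ do not affect the composition of these operations, so
\begin{equation}\label{eq:compose}
(PR)^*\Omega=R^*(P^*\Omega).
\end{equation}

Twist the theory of $F$ by the inverse equivariant Euler class of its normal bundle. For a class $\xi$ on $F$, let $\Omega^F_\xi$ be its correlators with any number of further insertions of $\xi$. The classes $\psi$ forget these insertions. Write $\tp$ for the ordinary cotangent classes. Double brackets denote genus zero descendant series of $F$ in \emph{vertical} classes, meaning $\beta=0$, with the background shown in the subscript. For dual bases $\phi_\alpha,\phi^\alpha$, put
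\[ S_\xi(z)\gamma:=\gamma+\sum_\alpha\lla\gamma,\phi_\alpha/(-z-\tp)\rra_\xi\,\phi^\alpha. \]
Define $S^Y(z)$ in the same way from the vertical invariants of $Y$, with zero background. Its coefficients are rational in $z$, and we expand them at $z=0$. Both operators satisfy $S(-z)^\dagger S(z)=1$. Let $[\ ]_+$ discard negative powers of $z$. We need three standard facts \cite{Giv}, \cite[Appendix~2]{CG}, \cite{Tseng}.
\begin{enumerate}
\item[(a)] The two-point function with insertions $\phi_\alpha/(-z-\tp)$ and $\phi_{\alpha'}/(-z'-\tp)$, viewed as a bivector, is $(\Delta-(S(z)\otimes S(z'))\Delta)/(z+z')$.
\item[(b)] Given a descendant background $\mathsf t(z)=O(y)$, there is a unique $\xi=O(y)$ such that $T(z):=z+[S_\xi^{-1}(\mathsf t-z)]_+$ vanishes at $z=0$. The two-point functions with backgrounds $\mathsf t$ and $\xi$ agree. For every power series $f(z)$,
\[ f(z)+\sum_\alpha\lla f(\tp),\phi_\alpha/(-z-\tp)\rra_{\mathsf t}\,\phi^\alpha=S_\xi[S_\xi^{-1}f]_+. \]
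\item[(c)] In a correlator with background $\xi$, an insertion $f(\tp)$ may be replaced by $[S_\xi^{-1}f]_+(\psi)$.
\end{enumerate}
Fact (c) is the Kontsevich--Manin formula. Its proof applies over $B$, because $\tp_i-\psi_i$ is the virtual divisor on which the $i$-th marking lies on a vertical rational tail with only background markings.

\begin{proposition}\label{prop:localization}
There is a class $\xi=O(y)$ such that $P(z):=S_\xi(z)^{-1}S^Y(z)$ is a power series in $z$ and $\Omega^Y=P^*\Omega^F_\xi$.
\end{proposition}
\begin{proof}
We apply virtual localization \cite{GP}. A component of a fixed stable map either maps to $F$ or covers an orbit closure. In the second case it is rational and vertical, with at most two special points, so stabilization of the map to $B$ contracts it. Call a connected component of the preimage of $F$ a vertex if it is not entirely contracted. The rest of the curve consists of vertical trees of genus zero. Each tree is a tail with one attaching node, a leg with one node and one marking, or a bridge with two nodes.

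Sum the contributions of all trees of each kind, including the factors that smooth the attaching nodes. Denote the results by $\mathsf t(z)$, $\mathsf l(z)\gamma$, and $\mathsf b(z,z')$, where $z,z'$ stand for $\tp$ at the vertices. We include in $\mathsf l$ the identity term, for a marking on a vertex. These are power series in $z,z'$, since the smoothing weights are nonzero. Then $\Omega^Y$ is a sum over stable graphs of correlators of $F$ with background $\mathsf t(\tp)$, legs $\mathsf l(\tp)\gamma\,\psi^a$, and edges $\mathsf b$.

Choose $\xi$ as in (b), and regard the insertions of $\mathsf t-\xi$ as extra markings. By (c), the extra markings carry $T(\psi)$, the legs carry $[S_\xi^{-1}\mathsf l]_+$, and the edges carry $[(S_\xi^{-1}\otimes S_\xi^{-1})\mathsf b]_+$. The factor $\psi^a$ on a leg may be computed with or without the extra markings. Indeed, the difference is supported on contracted rational tails, where the product of the classes $T(\psi)$ vanishes because $T(0)=0$.

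To identify these three series, localize the vertical genus zero invariants of $Y$ with one or two markings. The same trees occur. A marking with insertion $\phi_\alpha/(-z-\tp)$ at the end of a moving component contributes exactly as an attaching node with $\tp=z$. Using (a) and (b), we obtain
\begin{gather*}
[-zS^Y1]_+=\mathsf t-z,\qquad S^Y=S_\xi[S_\xi^{-1}\mathsf l]_+,\\
\frac{\Delta-(S^Y\otimes S^Y)\Delta}{z+z'}=\frac{\Delta-(S_\xi\otimes S_\xi)\Delta}{z+z'}+(S_\xi\otimes S_\xi)[(S_\xi^{-1}\otimes S_\xi^{-1})\mathsf b]_+.
\end{gather*}
In the last line, the first term on the right comes from maps with both markings on the same component of the preimage of $F$. The second identity shows that $P=[S_\xi^{-1}\mathsf l]_+$ is a power series. The first gives $T=z(1-P1)$, and the third gives the edge term in \eqref{eq:graph}.
\end{proof}

\section{The summand belonging to the fibration}\label{sec:summand}

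Define $I_Y$ by modifying \eqref{eq:IX}. For $r=2$, replace $x^k$ by $Q^k/\prod_i\prod_{l=1}^{k_i}(H_i+\lambda-lz)$. For $r=1$, replace it by $Q^k/\prod_{l=1}^{dk}(dH+c_1(E_1)+\lambda-lz)$ and allow $k\in\frac1d\Z_{\geq0}$. The products involving $\varepsilon_j$ then run over $0<l\leq k$ with $l-k\in\Z$. Each term is multiplied by the unit $\mathbf1_k$ of the sector indexed by $k$ modulo $\Z$.

Counting powers of $z$ gives $I_Y=1-c_0Q/z+O(z^{-2})$ at $z=\infty$, for a constant $c_0$ that is zero when $r=1$. The bundle $\OO(d)$ is globally generated and comes from the coarse space. The equivariant genus zero mirror theorem \cite{BCFK,CK,CCK}, applied with the structure groups of $E$ and $M$, therefore gives
\[ I_Y=e^{-c_0Q/z}S^Y(z)1. \]
From now on we absorb the exponential into $S^Y$ and add $c_0Q$ to $\xi$. This changes neither $P$ nor $\Omega^F_\xi$.

Let $\star$ denote the vertical quantum product, on $Y$ or on $F$ at $\xi$, and put $\sH:=(H\star)+c_0Q$ on $Y$. The divisor equation gives
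\begin{equation}\label{eq:flat}
(H-z\theta)S^Y=S^Y(\sH-z\theta),\qquad P(\sH-z\theta)=\bigl((H+\theta\xi)\star{}-z\theta\bigr)P.
\end{equation}
All these operators are $H^*(B)$-linear and homogeneous.

\begin{lemma}\label{lem:limit}
On $X$ one has $\xi=\xi_0+O(\lambda^{-1})$ and $P(z)1=I_0+O(\lambda^{-1})$, with $x$ fixed.
\end{lemma}
\begin{proof}
By homogeneity, $\xi|_X=\lambda f(x)+\xi'(x)+O(\lambda^{-1})$ and $P1|_X=p(x)+O(\lambda^{-1})$. Here $f$ and $p$ are scalars and $\xi'\in H^2(X)[[x]]$. As $\lambda\to\infty$, the twisted genus zero theory of $X$ tends to the untwisted theory with Novikov variable $x$. Thus
\[ I_Y|_X=S_\xi P1|_X=e^{-\lambda f/z}\bigl(p\,(1-\xi'/z+O(z^{-2}))+O(\lambda^{-1})\bigr). \]
The left side is $I_X+O(\lambda^{-1})$. Hence $f=0$, $p=I_0$, and $\xi'=\xi_0$.
\end{proof}

Let $\pr_X$ be the projection of $H^*(F)$ to $H^*(X)$. Put $\Pi(z):=P(z)^{-1}\pr_XP(z)$ and $\Pi:=\Pi(0)$.

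\begin{proposition}\label{prop:projector}
The coefficients of $\Pi(z)$ are matrices over $\RR$. For $N=3$, they are endomorphisms of $\HH$ over $\RR':=\C[y^{\pm1},\lambda,(\lambda^3-27y^3)^{-1}]$.
\end{proposition}
\begin{proof}
We first find a polynomial $f(p)$ with $f(0)=\lambda^{d}\delta$ for $r=1$ and $f(0)=\lambda^5\delta$ for $r=2$, such that $\sH f(\sH)$ is nilpotent. Work modulo $H^{>0}(B)$, and put $D:=H-z\theta$. The symbol of an operator in $Q$ and $D$ is obtained by setting $z=0$ and $D=p$.

For $r=1$, the recursion between the terms of $I_Y$ gives an annihilating operator with symbol $p^Nf(p)$, where $f(p)=(dp+\lambda)^d-d^NQ$.

For $r=2$, the eigenvalues of $H\star$ on the equivariant quantum cohomology of $\Gr(2,6)$ are the sums $t_i+t_j$, $i<j$, of roots of $t^5(t+\lambda)+Q$ \cite{Kim}. Let $\chi(p,Q)$ be the characteristic polynomial. The quantum $D$-module is finitely generated over the noetherian ring $\C[\lambda,z]\langle Q,D\rangle$, and a lift of $\chi$ maps it into its multiples of $z$. Apply the Artin--Rees lemma to the submodule generated by $1$. We obtain an operator $\sum_jQ^jp_j(D,z)$ that annihilates the $J$-function and whose symbol is a power of $\chi$. Then $\sum_jQ^j\prod_{l=1}^j(D-lz)^5p_j(D,z)$ annihilates $I_Y$, and its symbol is a power of $\chi(p,Qp^5)$.

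As $p\to0$, one root of $t^5(t+\lambda)+Qp^5$ tends to $-\lambda$. The other five are asymptotic to $p\,\zeta^i(-x)^{1/5}$, where $\zeta=e^{2\pi i/5}$. Hence $\chi(p,Qp^5)=p^{10}f(p)$, with
\[ f(0)=\lambda^5\bigl(1+(1+\zeta)^5x\bigr)\bigl(1+(1+\zeta^2)^5x\bigr)=\lambda^5(1-11x-x^2). \]

In both cases, \eqref{eq:flat} shows that a power of $\sH f(\sH)$ sends $1$ into the ideal generated by $H^{>0}(B)$. This ideal is nilpotent, so $\sH f(\sH)$ is nilpotent. Since $f(0)$ is a unit, the projector onto the generalized kernel of $\sH$ is a polynomial in $\sH$ over $\RR$. On its complement, $\sH$ is invertible over $\RR$.

By \eqref{eq:flat}, $P(0)$ conjugates $\sH$ to $(H+\theta\xi)\star$. On $X$ this operator raises the cohomological degree, by Lemma~\ref{lem:limit} and the virtual dimension. On $G''$ it is invertible, since $H=-\lambda/d$ there modulo nilpotents. Thus the projector just found is $\Pi$.

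Finally, write $\Pi(z)=\sum_k\Pi_kz^k$. Equation \eqref{eq:flat} gives $[\sH,\Pi_k]=\theta\Pi_{k-1}$. This determines the off-diagonal blocks of $\Pi_k$ over $\RR$, because $\sH$ is nilpotent on one summand and invertible on the other. The equation $\Pi(z)^2=\Pi(z)$ determines the diagonal blocks. For $N=3$ the same argument works over $\RR'$, since $\sH$ preserves $\HH[y]$.
\end{proof}

We have $\Pi(-z)^\dagger=\Pi(z)$. Kato's formula for a pair of projections \cite[I, \S4.6]{Kato} defines
\begin{equation}\label{eq:R}
R(z):=\bigl(\Pi(z)\Pi+(1-\Pi(z))(1-\Pi)\bigr)\bigl(1-(\Pi(z)-\Pi)^2\bigr)^{-1/2}.
\end{equation}
It satisfies $R(0)=1$, $R(-z)^\dagger R(z)=1$, and $R\Pi R^{-1}=\Pi(z)$. Its coefficients lie in $\RR$, and in $\RR'$ for $N=3$. Moreover, $PR$ maps $\im\Pi$ to $H^*(X)$ and $\ker\Pi$ to $H^*(G'')$.

The series $I_Y$ does not determine the action of $PR$ on $V_1$. This summand contains the classes of fibral divisors and extra sections, so it reflects the singular fibers. The next lemma supplies what we need. Let $V_1^k$ be its part of degree $k$, and put
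\[ \mathcal Q^k:=V_1^{\geq k}+H^{\geq k}(B)\cdot H^*(F). \]

\begin{lemma}\label{lem:middle}
The operators $P$, $\Pi$, and $R$ preserve $\mathcal Q^{k+1}$ and $V_1^k\oplus\mathcal Q^{k+1}$. They act as the identity on the quotient.
\end{lemma}
\begin{proof}
Call a class on $F$ ambient if its component on $X$ is restricted from $G$. For $\kappa\in V_1^k$ and ambient $a$, the class $\pi_*(a\kappa)$ has degree at least $k+1$. Indeed, $a$ is an $H^*(B)$-linear combination of monomials in the Chern classes of $\mathcal S$, and the monomials $1$ and $H$ contribute zero.

Let $O$ be a coefficient of $S^Y$, $S_\xi$, or their inverses. Then $O$ and $O^\dagger$ preserve ambient classes. To see this, recall that the vertical genus zero virtual class of $Y$ or $X$ is the localized Euler class of the bundle of sections of $\OO(d)\otimes M$ on the ambient moduli space \cite{KKP}. Evaluation at the output marking is a surjection of this bundle onto $\ev^*(\OO(d)\otimes M)$. So the output is the restriction of the ambient pushforward formed with the Euler class of the kernel. For $S_\xi$ we also need $\xi$ to be ambient. This follows by induction on the power of $y$, since the coefficient of $z^{-1}$ in $S_\xi^{-1}S^Y1$ is zero.

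Pairing $O\kappa$ with ambient classes now shows that its components in $V_0$, $V_2$, and $H^*(G'')$ lie in $H^{\geq k+1}(B)\cdot H^*(F)$. By localization, the block of $O$ from $X$ to $X$ is given by cycles on $X\times_BX$. Flatness makes this scheme irreducible of dimension $\dim X+1$. The only such correspondences that lower the degree are therefore the multiples of $\pi^*\pi_*$, and these kill $\kappa$. Hence $O\kappa\in V_1^k\oplus\mathcal Q^{k+1}$. Together with $H^*(B)$-linearity, this shows that $O$ preserves both subspaces. So do $P^{\pm1}$, $\sH$, $\Pi(z)$, and $R$.

Denote the induced operators on the quotient by brackets. The operator $(H+\theta\xi)\star$ raises the degree on $X$, so it induces zero. Thus \eqref{eq:flat} becomes $[P][\sH]=-z\theta[P]$. Setting $z=0$ gives $[\sH]=0$. Then $[P]$ is independent of $y$, and so it is the identity. Since $[\pr_X]=1$, we also have $[\Pi(z)]=[R]=1$.
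\end{proof}

\section{The leading term of the graph sum}\label{sec:leading}

Put $\Lambda:=\pi^*\pi_*$. It is self-adjoint, with $\Lambda^2=0$ and $\Lambda1=0$. For a series $\varphi$, let $\langle\ \rangle^\varphi$ be the transform of \eqref{eq:series} by $1+z\varphi\Lambda$. In \eqref{eq:graph} the legs and edges are
\begin{equation}\label{eq:Feynman}
(\gamma+\varphi\psi\Lambda\gamma)\psi^a,\qquad-\varphi\sum_k\pi^*e_k\otimes\pi^*e^k,
\end{equation}
and there are no extra markings. By \eqref{eq:compose}, these transforms are additive in $\varphi$.

Let $i$ be the inclusion of $X\times_BB'=\{v=0\}$ in $Y$. Put $\nu:=H+c_0Q-h+L\,\theta\delta/(2\delta)$. Define $j:H^*(X)\to\HH\otimes\RR$, for $\alpha\in H^*(B)$ and $\kappa\in V_1$, by
\[ j(\pi^*\alpha):=\alpha,\qquad j(\kappa):=\lambda^{-r}i_*\kappa,\qquad j(W\pi^*\alpha):=\delta\nu\alpha. \]

\begin{proposition}\label{prop:formula}
There is a series $\varphi\in\C[[x]]$ with the following property. Let $n\geq1$, and let $\gamma_i\in V_{w_i}$ be homogeneous with $\sum_i(a_i+\deg\gamma_i)$ equal to the virtual dimension for $X$. Put $w:=2g-2+\sum_iw_i$. Then
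\begin{equation}\label{eq:formula}
(R^*\Omega^Y)_{g,\beta}\bigl(\Pi j(\gamma_1)\psi^{a_1},\dots,\Pi j(\gamma_n)\psi^{a_n}\bigr)=\pm\lambda^e\varpi_\beta^{-1}I_0^{-w}\langle\gamma_1\psi^{a_1},\dots,\gamma_n\psi^{a_n}\rangle^\varphi_{g,\beta}
\end{equation}
for an integer $e$. For $N=3$, one has $e=2g-2-c_1(M)\cdot\beta$. The series $\varphi$ is the same for $X$ as for a smooth fiber, regarded as a fibration over a point.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:localization} and \eqref{eq:compose}, $R^*\Omega^Y=(PR)^*\Omega^F_\xi$. The operator $PR$ is block diagonal, and the legs lie in $\im\Pi$. Since the graphs are connected, all their vertices belong to $X$.

Put $\Phi(z):=P(z)R(z)\Pi j$, an endomorphism of $H^*(X)$ that is homogeneous of degree zero. Its constant term in $z$ is $\pr_XP(0)j$. We compute it to leading order in $\lambda^{-1}$. Lemma~\ref{lem:limit} gives $\Phi(z)1=I_0+O(\lambda^{-1})$. Lemma~\ref{lem:middle} gives $\Phi(z)\kappa=\kappa+O(\lambda^{-1})$, because classes of $\mathcal Q^{k+1}$ on $X$ have degree at least $k+1$. By \eqref{eq:flat} and Lemma~\ref{lem:mirror},
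\[ \pr_XP(0)(H+c_0Q)=I_0(H+\theta\xi_0)+O(\lambda^{-1}),\qquad H+\theta\xi_0=\frac W{\delta I_0^2}+h-\frac{\theta\delta}{2\delta}L. \]
Hence $\Phi(0)W=I_0^{-1}W+O(\lambda^{-1})$. By homogeneity, the only other term of $\Phi(z)W$ of order $\lambda^0$ is a scalar multiple of $z$. We write it as $zN\varphi/I_0$. This defines $\varphi$. All the operators involved are vertical and commute with restriction to a smooth fiber, which proves the last assertion. By $H^*(B)$-linearity,
\begin{equation}\label{eq:Phi}
\Phi(0)|_{V_k}=I_0^{1-k}+O(\lambda^{-1}),\qquad\Phi(z)\Phi(0)^{-1}=1+z\varphi\Lambda+O(\lambda^{-1}).
\end{equation}
Since $P(0)$ is an isometry, the edges of the graph sum are those of the operator $\Phi(z)\Phi(0)^{-1}$ for the twisted pairing.

Expand the legs, edges, extra markings, background, and twisting classes in $\lambda^{-1}$. Each further power of $\lambda^{-1}$ raises the total degree of the integrands by one. The virtual dimensions at the vertices depend only on their base classes. By our hypothesis on degrees, the leading terms already fill these dimensions. Hence no other terms contribute.

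The leading term of the twisting class at a vertex is $\prod(\pm\lambda)^{-\chi}$. Here the product runs over the two summands of the normal bundle, and $\chi$ is the Euler characteristic of the pullback to the curve. Each edge carries the leading term of the Euler class of the normal bundle. Together these factors replace $Q$ by $x$ and give $\pm\lambda^e$. For $N=3$ the summands are $\OO(3)\otimes M$ and $\OO_X$, which gives the stated value of $e$.

By the divisor equation and Lemma~\ref{lem:mirror}, the background $\xi_0$ changes $x^{H\cdot b}$ into
\[ x^{H\cdot b}e^{\xi_0\cdot b}=q^{W\cdot b}\varpi_{\pi_*b}^{-1}. \]
The extra markings carry $\psi(1-I_0)$. By the dilaton equation they multiply a vertex by $I_0^{-(2g_v-2+n_v)}$, and the product over all vertices is $I_0^{-(2g-2+n)}$. By \eqref{eq:Phi}, the legs supply $\prod_iI_0^{1-w_i}$. What remains is the graph sum \eqref{eq:Feynman}.
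\end{proof}

By Lemma~\ref{lem:finite} and Proposition~\ref{prop:projector}, the left side of \eqref{eq:formula} lies in $\RR$. After division by $\lambda^e$, it is a Laurent series in $x$. Therefore
\begin{equation}\label{eq:rational}
\langle\gamma_1\psi^{a_1},\dots,\gamma_n\psi^{a_n}\rangle^\varphi_{g,\beta}\in\varpi_\beta I_0^w\cdot\C[x^{\pm1},\delta^{-1}].
\end{equation}
If the condition on degrees fails, the left side is zero.

\section{Regularity and the anomaly equation}\label{sec:proof}

For $N=4,5$, the series \eqref{eq:rational} is a modular form of weight $w$ and character $\chi_\beta$. For $N=3$ we must exclude poles over $x=\infty$, which corresponds to $\lambda=0$.

\begin{proposition}\label{prop:regular}
For $N=3$, the series \eqref{eq:rational} is holomorphic on $\mathbb H$.
\end{proposition}
\begin{proof}
Here $B'=B\times\C$. Write $\mu:=c_1(M)$. The complement of $\{v=0\}$ in $Y$ is a vector bundle over $G''$, so the Gysin sequence shows that $\HH$ is free over $\C[\lambda]$. We extend scalars to $\RR'$. Let $\HH^\vee$ be the dual lattice for the pairing. It contains the compactly supported classes. It also contains $\lambda\HH$, because $Y$ is proper over $\C$. The diagonal of $Y$ is an equivariant class, so $\HH^\vee\subset\HH$. We claim that
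\begin{equation}\label{eq:claims}
\Pi\HH\subset\HH^\vee,\qquad\Pi(3H+\mu)\in\lambda\HH.
\end{equation}

Expand at $z=\infty$, so that $S^Y=1+S_1/z+\cdots$ with coefficients preserving $\HH$. Congruences are modulo $\lambda$. Modulo $\lambda$, the factors of $I_Y$ involving $3H+\mu$ cancel. With $D=H-z\theta$, we obtain
\[ \Bigl(\prod_j(D+\varepsilon_j)-y^3\Bigr)I_Y\equiv\omega:=\omega_0+y\mathbf1_{1/3}+y^2\mathbf1_{2/3},\qquad\omega_0:=\prod_j(H+\varepsilon_j)=[G'']. \]
By \eqref{eq:flat}, $(S^Y)^{-1}\omega$ is congruent to a polynomial in $z$. It is therefore congruent to $\omega$, and
\begin{equation}\label{eq:omega}
\Bigl(\prod_j(\sH+\varepsilon_j)-y^3\Bigr)1\equiv\omega,\qquad S_1\omega\equiv0.
\end{equation}
The class $3H+\mu$ restricts to $-\lambda$ on $G''$, so $(3H+\mu)\omega\equiv0$. Applying \eqref{eq:flat} once more gives $(3\sH+\mu)\omega\equiv3S_1\theta\omega$.

We show that $S_1$ kills each term of $\omega$ modulo $\lambda$. The classes $\omega_0$, $\mathbf1_{1/3}$, and $\mathbf1_{2/3}$ have degrees $3$, $2$, and $1$. The operator $S_1$ raises the total degree by one, and its coefficient of $y^k$, where $k\geq1$, shifts the sector by $k/3$. So the untwisted part of the image of each class has cohomological degree at most one. It is supported on the irreducible divisor $\{t=0\}$, whose class is $-\lambda$. Hence it is divisible by $\lambda$. For reasons of degree, $S_1\mathbf1_{2/3}$ has no twisted part. By the symmetry of $S_1$, the twisted part of $S_1\omega_0$ is computed by pairing $\omega_0$ with the untwisted parts just considered, so it is also divisible by $\lambda$. Thus $S_1\mathbf1_{2/3}\equiv S_1\omega_0\equiv0$, and \eqref{eq:omega} gives $S_1\mathbf1_{1/3}\equiv0$. It follows that $(3\sH+\mu)\omega\equiv0$.

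The operator in \eqref{eq:omega} is invertible on $\Pi\HH$, because $\sH$ is nilpotent there. So $\Pi1$ is congruent to a quantum multiple of $\omega$. This proves the second claim in \eqref{eq:claims}. The first follows because $\omega$ has compact support and the self-adjoint operators of quantum multiplication preserve $\HH^\vee$.

Lemma~\ref{lem:mirror} gives $\nu=H+\mu/3-L/(2\delta)$, and $1/\delta=\lambda^3/(\lambda^3-27y^3)$. By \eqref{eq:claims}, we conclude that
\[ \lambda^{k}\,\Pi j(\gamma)\in\HH^\vee\qquad(\gamma\in V_k). \]
The evaluation maps of $Y$ are proper. Hence a correlator with one insertion in $\HH^\vee$ and the others in $\HH$ is regular at $\lambda=0$. The operator $R$ preserves $\HH$, and by unitarity it preserves $\HH^\vee$. Each edge of $R^*\Omega^Y$ thus lies in both $\HH^\vee\otimes\HH$ and $\HH\otimes\HH^\vee$. In each graph, choose a spanning tree rooted at the vertex of the first leg. Every other vertex receives an insertion in $\HH^\vee$ from the edge leading toward the root. So $\lambda^{\sum w_i}$ times the left side of \eqref{eq:formula} is regular at $\lambda=0$.

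Since $x=y^3/\lambda^3$, the rational function $\varpi_\beta^{-1}I_0^{-w}\langle\cdots\rangle^\varphi$ is $O(|x|^{(w-\mu\cdot\beta)/3})$ as $x\to\infty$. Also $\varpi_\beta=O(|x|^{\mu\cdot\beta/3})$. Hence $\langle\cdots\rangle^\varphi=O(|xI_0^3|^{w/3})$. The function $xI_0^3$ is finite and nonzero at the elliptic points, so the singularities are removable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $N=3,4,5$ and $n\geq1$. We have shown that each $\langle\Gamma\rangle^\varphi_{g,\beta}$ is modular, of the asserted weight and character. To identify $\varphi$, apply this result to a smooth fiber. For an elliptic curve,
\[ \langle W\rangle_1=NC,\qquad\langle\psi\rangle_1=0,\qquad\langle W,1,1\rangle_0=N. \]
By \eqref{eq:Feynman}, $\langle W\rangle_1^\varphi=N(C-\varphi/2)$. Hence $2C-\varphi$ is a modular form of weight two.

Give the parameter of the transform weight two. The rules \eqref{eq:Feynman} then preserve the total weight. An edge lowers $\sum_v(2g_v-2)$ by two and inserts classes of $V_0$, while $\Lambda$ maps $V_2$ to $V_0$ and kills $V_0\oplus V_1$. The characters $\chi_\beta$ are multiplicative in $\beta$. Transforming $\langle\ \rangle^\varphi$ by $2C-\varphi$ therefore shows that $\langle\Gamma\rangle^{2C}_{g,\beta}$ is modular, of the same weight and character.

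For $N=1,2$, apply this to $4H/N$. The spaces $V_k$ and the series $C$ are unchanged, and the modular variable becomes $N\tau/4$. The matrix $\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$ acts on $\tau$ as $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$, so $\langle\Gamma\rangle^{2C}_{g,\beta}$ is an eigenform of the latter. Its exponents lie in $-h\cdot\beta+\Z$, so it is also an eigenform of $\tau\mapsto\tau+1$. The eigenvalues are those in \eqref{eq:character}, and the two matrices generate $\Gamma_1(N)$. Thus $\langle\Gamma\rangle^{2C}_{g,\beta}$ is modular in these cases too.

For every $N\leq5$, the series \eqref{eq:series} is the transform of $\langle\ \rangle^{2C}$ by $-2C$. This expresses it as a polynomial in $C$ with modular coefficients. Differentiating \eqref{eq:Feynman} in the parameter either inserts $\psi\Lambda$ on one leg or adds one edge, with a factor $-1/2$ when the ends of the edge are ordered. Multiplication by $-2$ gives \eqref{eq:HAE}.

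Finally, the case $n=0$ follows from $n=1$. Use the divisor equation for an ample class of $B$ if $\beta\ne0$, and the dilaton equation if $\beta=0$.
\end{proof}

\section{The transformation law for Calabi--Yau threefolds}\label{sec:CY}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
By the divisor equation, the part of $F_{g,\beta}$ of degree $k$ in $m$ is $(2\pi i)^k\langle m,\dots,m\rangle_{g,\beta}/k!$. It has weight $2g-2+k$. Hence $Z_\beta$ has weight zero and character $\chi_\beta$ when $u$ and $m$ have weight $-1$.

We apply \eqref{eq:HAE} with $\beta\ne0$. Its last term vanishes because $\pi_*m=0$. Since $H^1(B)=0$, the virtual dimension and the unit axiom leave only the terms in which $e_k$ and $e^k$ are divisors. For a divisor $D$ on $B$, the only nonzero factors of base degree zero are
\[ \langle m,m,\pi^*D\rangle_{0,0}=D\cdot\pi_*(m^2),\qquad\langle\pi^*D\rangle_{1,0}=-\tfrac1{24}c_2(X)\cdot\pi^*D=\tfrac12K_B\cdot D. \]
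The last equality follows from Riemann--Roch for $\pi^*\OO_B(D)$ and $R^1\pi_*\OO_X=K_B$. Therefore
\[ \frac{\partial F_{g,\beta}}{\partial C}=\beta\cdot(\beta+K_B)F_{g-1,\beta}-4\pi^2\beta\cdot\pi_*(m^2)F_{g,\beta}+\sum_{\substack{g_1+g_2=g\\\beta_1+\beta_2=\beta,\ \beta_i\ne0}}(\beta_1\cdot\beta_2)F_{g_1,\beta_1}F_{g_2,\beta_2}. \]
Exponentiating gives $\partial Z_\beta/\partial C=4\pi^2\iota_\beta Z_\beta$. So the coefficients of $e^{-4\pi^2\iota_\beta C}Z_\beta$ are modular. The corollary now follows from
\[ C(\sigma\tau)=(c\tau+d)^2C(\tau)-\frac{c(c\tau+d)}{4\pi iN}.\qedhere \]
\end{proof}

\begin{example}
Let $X\subset\PP^2\times\PP^2$ be a general hypersurface of bidegree $(3,3)$, projected to the second factor. It has no section. Here $N=3$, the bundle $E$ is trivial, and $M=\OO(3)$. For a line $\beta$, we have $\varpi_\beta=x^{-1/2}\delta^{3/2}$. The first three genus zero invariants over $\beta$, computed in \cite{HKTY}, agree with the expansion
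\[ \varpi_\beta I_0^{-2}\,\frac{189+1458x}{\delta^3}=q^{-1/2}\bigl(189+8262q+142884q^2+\cdots\bigr). \]
This has the form \eqref{eq:rational}, and its rational factor satisfies the bound $O(|x|^{-5/3})$ from the proof of Proposition~\ref{prop:regular}.
\end{example}

\begin{thebibliography}{99}\small
\bibitem{BCKS} V. Batyrev, I. Ciocan-Fontanine, B. Kim, and D. van Straten, \emph{Conifold transitions and mirror symmetry for Calabi--Yau complete intersections in Grassmannians}, Nuclear Phys. B 514 (1998).
\bibitem{BCFK} A. Bertram, I. Ciocan-Fontanine, and B. Kim, \emph{Two proofs of a conjecture of Hori and Vafa}, Duke Math. J. 126 (2005).
\bibitem{Beukers} F. Beukers, \emph{Irrationality proofs using modular forms}, Ast\'erisque 147--148 (1987).
\bibitem{BE} D. Buchsbaum and D. Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).
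\bibitem{CFHR} F. Catanese, M. Franciosi, K. Hulek, and M. Reid, \emph{Embeddings of curves and surfaces}, Nagoya Math. J. 154 (1999).
\bibitem{CGL} H.-L. Chang, S. Guo, and J. Li, \emph{Polynomial structure of Gromov--Witten potential of quintic 3-folds}, Ann. of Math. 194 (2021).
\bibitem{CCK} D. Cheong, I. Ciocan-Fontanine, and B. Kim, \emph{Orbifold quasimap theory}, Math. Ann. 363 (2015).
\bibitem{CK} I. Ciocan-Fontanine and B. Kim, \emph{Wall-crossing in genus zero quasimap theory and mirror maps}, Algebr. Geom. 1 (2014).
\bibitem{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem{CGT} T. Coates, A. Givental, and H.-H. Tseng, \emph{Virasoro constraints for toric bundles}, Forum Math. Pi 12 (2024).
\bibitem{FL} H. Fan and Y.-P. Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in all genera}, Geom. Topol. 23 (2019).
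\bibitem{FCKS} C. Fierro Cota, A. Klemm, and T. Schimannek, \emph{Topological strings on genus one fibered Calabi--Yau 3-folds and string dualities}, arXiv:1910.01988.
\bibitem{Giv} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).
\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem{GJR} S. Guo, F. Janda, and Y. Ruan, \emph{Structure of higher genus Gromov--Witten invariants of quintic 3-folds}, arXiv:1812.11908.
\bibitem{HKTY} S. Hosono, A. Klemm, S. Theisen, and S.-T. Yau, \emph{Mirror symmetry, mirror map and applications to complete intersection Calabi--Yau spaces}, Nuclear Phys. B 433 (1995).
\bibitem{HKK} M.-x. Huang, S. Katz, and A. Klemm, \emph{Topological string on elliptic CY 3-folds and the ring of Jacobi forms}, arXiv:1501.04891.
\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.
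\bibitem{Kim} B. Kim, \emph{On equivariant quantum cohomology}, Int. Math. Res. Not. (1996).
\bibitem{KKP} B. Kim, A. Kresch, and T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem{KSS} J. Knapp, E. Scheidegger, and T. Schimannek, \emph{On genus one fibered Calabi--Yau threefolds with 5-sections}, arXiv:2107.05647.
\bibitem{Kollar} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem{Lho} H. Lho, \emph{Gromov--Witten invariants of Calabi--Yau fibrations}, arXiv:1904.10315.
\bibitem{OP1} G. Oberdieck and A. Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).
\bibitem{OP2} G. Oberdieck and A. Pixton, \emph{Gromov--Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. 23 (2019).
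\bibitem{OS} G. Oberdieck and J. Shen, \emph{Curve counting on elliptic Calabi--Yau threefolds via derived categories}, J. Eur. Math. Soc. 22 (2020).
\bibitem{OkP} A. Okounkov and R. Pandharipande, \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006).
\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, \emph{Relations on $\Mbar_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).
\bibitem{PS} B. Pioline and T. Schimannek, \emph{Revisiting the quantum geometry of torus-fibered Calabi--Yau threefolds}, arXiv:2510.23722.
\bibitem{Tseng} H.-H. Tseng, \emph{Orbifold quantum Riemann--Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).
\bibitem{Wang} X. Wang, \emph{Quasi-modularity and holomorphic anomaly equation for the twisted Gromov--Witten theory: $\OO(3)$ over $\PP^2$}, arXiv:1906.11643.
\bibitem{Zagier} D. Zagier, \emph{Integral solutions of Ap\'ery-like recurrence equations}, in Groups and symmetries, CRM Proc. Lecture Notes 47 (2009).
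\bibitem{Zhao} L. Zhao, \emph{Gopakumar--Vafa invariants and Mordell--Weil lattices}, arXiv:2611.23735.
\end{thebibliography}
\end{document}
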